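\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\partial}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\bv}{\mathbf v}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\bG}{\mathbf G}
\newcommand{\bR}{\mathbf R}
\newcommand{\bM}{\mathbf M}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Dispersing Kelvin waves on a vortex filament]{Dispersing Kelvin waves on a vortex filament: global solutions of the Euler equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

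\begin{abstract}
We consider the incompressible Euler equations in $\R^3$ near a straight vortex filament with a uniform core. Kelvin found its linear waves in 1880, and linear theory predicts that a localized packet of them spreads along the filament and decays. We construct exact solutions that do this for all large times. The asymptotic profile of the packet is prescribed and may have any size. The solutions have Lipschitz velocity and differ from the straight vortex by a field of finite energy. They have no continuous symmetry, do not move rigidly, and decay like $t^{-1/2}$ with a logarithmic correction of the phase. They appear to be the first vortex filaments without symmetry whose non-rigid motion is followed for infinite time.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Euler equations
\begin{equation}\label{euler}
u_t+(u\cdot\nabla)u+\nabla p=0,\qquad \dv u=0\qquad\text{in }\R^3,
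\end{equation}
with vorticity $\omega=\curl u$. We write $x=(y,z)\in\R^2\times\R$, use polar coordinates $(r,\theta)$ for $y$, and set $Jv=e_3\times v$. The classical model of a straight vortex filament is the Rankine vortex
\[
u_R=\min(1,r^{-2})\,Jy,\qquad \omega_R=2e_3\,1_{\{r<1\}} .
\]
Every core radius and every nonzero circulation reduce to this case by scaling.

Kelvin \cite{kelvin} solved the equations linearized at $u_R$. For each integer $m\ge1$ and wavenumber $k\neq0$ there are waves proportional to
\[
e^{i(m\theta+kz+(\mu-m)t)},\qquad 0<|\mu|\le2 .
\]
Here $\mu$ is the frequency seen from the frame that turns with the core. It lies on one of countably many analytic branches $\mu=\mu(k)$. For $m=1$ there is a \emph{bending branch}, which deforms the filament into a helix and satisfies
\begin{equation}\label{bend}
\mu(k)=1+\tfrac12k^2\log(1/|k|)+O(k^2)\qquad\text{as }k\to0;
\end{equation}
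see \cite{kelvin} and \cite[Ch.~12]{saffman}. To leading order, $\mu-1$ is the frequency that the binormal flow of Da Rios assigns to that helix.

\medskip
D\'avila, del Pino, Musso and Wei \cite{ddmw} constructed exact helical filaments that exist for all time. Their proof uses screw symmetry to reduce \eqref{euler} to the plane. Axial symmetry plays the same role for vortex rings \cite{fraenkel,ghh,gjz}. For curves without symmetry, the vortex filament conjecture concerns the limit of vanishing thickness on a bounded interval of rescaled time; see \cite{js}, and \cite{djmw} for the Gross--Pitaevskii equation. It makes no statement about $t\to\infty$.

A disturbance of finite energy on a straight filament has no screw symmetry. It is a superposition of Kelvin waves, and in the linear theory it disperses. Whether \eqref{euler} has solutions with this behaviour does not follow from any general theory, since three-dimensional solutions are not known to stay regular; see \cite{abc} on singularity formation. The purpose of this paper is {\bf to construct} them.

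\medskip
Fix $m\ge1$ and a branch $\mu$. We call a compact interval $I\subset\R\setminus\{0\}$ \emph{admissible} if
\[
|\mu|>1\quad\text{and}\quad\mu''\ne0\qquad\text{on }I .
\]
By \eqref{bend} and analyticity, on the bending branch this holds for every compact interval of small nonzero wavenumbers that avoids the isolated zeros of $\mu''$. Put $\nu=\mu-m$. For $\zeta\in-\nu'(I)$ let $k(\zeta)\in I$ be the wavenumber with group velocity $-\nu'(k)=\zeta$, and let
\begin{equation}\label{phase}
\phi(t,z)=kz+\nu(k)t,\qquad k=k(z/t).
\end{equation}
Then $\phi_z=k$ and $\phi_t=\nu(k)$. Recall that a function $A$ is of Gevrey class $\sigma$ if $|A^{(j)}|\le C^{j+1}j!^\sigma$ for all $j$.

\begin{theorem}\label{teo1}
There is $\sigma>1$ with the following property. Let $I$ be admissible, and let $A$ be a real function of Gevrey class $\sigma$ with compact support in the interior of $-\nu'(I)$. Then there are $T_0$, a smooth real function $\Theta$ and a solution $u$ of \eqref{euler} on $[T_0,\infty)$, Lipschitz in $x$, such that the following hold.

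The vorticity vanishes outside a tube $\Omega(t)=\{r<1+h(t,\theta,z)\}$ with $C^2$ boundary, and it is $C^1$ in $\overline{\Omega(t)}$. Uniformly in $(\theta,z)$,
\begin{equation}\label{asym}
h=\frac{2}{\sqrt t}\,A\Big(\frac zt\Big)\cos\Big(m\theta+\phi(t,z)+\Theta\Big(\frac zt\Big)\log t\Big)+O(t^{-11/20}).
\end{equation}
Moreover
\[
\|u-u_R\|_{L^\infty(\R^3)}+\|\omega-2e_3\|_{L^\infty(\Omega(t))}\le Ct^{-1/2},\qquad \|u-u_R\|_{L^2(\R^3)}\le C .
\]
\end{theorem}

No smallness of $A$ is required. The function $\Theta$ is quadratic in $A$ and is given by \eqref{Theta}. We will also see that $h\to0$ as $|z|\to\infty$. Together with \eqref{asym}, this shows that for $A\ne0$ and $t$ large the tube is invariant under no one-parameter group of rigid motions. On the bending branch the filament is a helix whose radius and pitch vary along it, and it straightens as $t\to\infty$.

The theorem prescribes the final state. It does not assert that every small perturbation of $u_R$ disperses. The solutions are vortex patches in the sense of \cite{gsr}: the vorticity jumps across $\pp\Omega(t)$, as it does for $u_R$.

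\medskip
The main obstacle is that the decay $t^{-1/2}$ is not integrable. A curved core is subject to parametric resonances with a growth rate proportional to its curvature \cite{fh}, and our estimate for the equations linearized at the packet loses a factor $e^{C\sqrt t}$. An approximate solution of any algebraic order is therefore not enough. We construct one whose error is $O(e^{-ct^{0.55}})$. This uses three facts.
\begin{it}
\end{it}
\begin{enumerate}
\item In a frame that twists with the phase $\phi$, the packet varies slowly in $(t,z)$.
\item The linear frequencies in the rotating frame are at most $2$ in modulus. Since $|\mu|>1$, no higher harmonic of the packet is resonant.
\item At the critical order, the mean flow is driven by the modulus of the amplitude and acts back only on its phase.
\end{enumerate}
They allow an iteration in which each step halves the error and costs a fixed number of slow derivatives. At time $t$ we can afford about $t^{0.55}$ steps.

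\medskip
Linear stability of columnar vortices was proved by Gallay and Smets \cite{gs1,gs2}; see \cite{mrz} for recent decay results. Guo, Pausader and Widmayer \cite{gpw} obtained global axisymmetric solutions near a rigid rotation of the whole space, where the linear decay is $t^{-1}$. Planar vortex configurations were built backwards from infinite time in \cite{ddmp}. A cubic modulation equation for waves on a vortex core was derived formally by Leibovich and Ma \cite{lm}, following Hasimoto \cite{hasimoto}.

Several of our tools have known origins. Solving from infinity with a logarithmic phase goes back to Ozawa \cite{ozawa}, and Gevrey spaces were used in long-range scattering by Ginibre and Velo \cite{gv}. Stopping an iteration after a large number of steps to obtain an exponentially small error is the method of Neishtadt \cite{neishtadt}. The splitting into mean flow and displacement is that of Andrews and McIntyre \cite{am}; see \cite{gilbert} for its use on slender vortices. The energy in Section~\ref{sec:lin} is modelled on Arnold's second variation in the rotating frame.

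\section{Solutions carried by a vortex tube}\label{sec:tube}

Let $D$ be the unit disc and $\CC=D\times\R$. We write $H^s_\pm$ for the functions on $\{r<2\}$ that are of class $H^s$ on each side of $r=1$, and use the same notation on a cross-section. The generator of rotations $\LL_\theta$ equals $\pp_\theta$ on scalars and $\pp_\theta-J$ on vector fields. A field has \emph{mode} $j$ if $\LL_\theta=ij$ on it. A bar denotes the part of mode $0$, which we call the mean, and a prime denotes the rest.

We describe a tube by a small displacement $Y:\CC\to\R^3$ and a twist $q(r,z)$. We extend $Y$ by a fixed higher-order reflection in $r$ and a radial cut-off, so that it vanishes for $r\ge3/2$. Put
\[
\Phi=\mathrm{id}+Y,\qquad g=D\Phi^TD\Phi,\qquad \mathbf a=(\det D\Phi)\,g^{-1}.
\]
In $\CC$ consider the vector field and the corresponding closed two-form
\[
\Omega_*=2\pp_z-q\,\pp_\theta,\qquad \omega_*=r\,dr\wedge(2\,d\theta+q\,dz).
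\]
The vorticity is the push-forward of $\omega_*$. That is, $\omega\circ\Phi=D\Phi\,\Omega_*/\det D\Phi$ in $\CC$, and $\omega=0$ outside $\Phi(\CC)$. The form $\omega_*1_\CC$ has the primitive
\[
v_*=\min(r^2,1)\,d\theta+W\,dz,\qquad W[q]=-1_{\{r<1\}}\int_r^1q\,r'dr' .
\]
Identifying one-forms with vectors, the velocity is
\begin{equation}\label{vel}
u=u_R+\mathbb P(\Phi_*v_*-u_R),
\end{equation}
where $\mathbb P$ is the Leray projection. The field $\Phi_*v_*-u_R$ vanishes for $r\ge2$.

Let $U=u\circ\Phi$ and $V=U-u_R$. Pulling back the equation $-\Delta u=\curl\omega$ gives
\begin{equation}\label{G}
\begin{gathered}
-\Delta V_i=\dv\bG_i,\\
\bG_i=(\mathbf a-I)\nabla(u_R+V)_i-1_\CC\big[D\Phi^{-1}(e_i\times D\Phi\,\Omega_*)-2e_i\times e_3\big].
\end{gathered}
\end{equation}
The source $\bG$ vanishes for $r\ge3/2$. Thus $V=\KK\bG$ in $\{r<2\}$, where $\KK=(-\Delta)^{-1}\dv$. After a Fourier transform in $z$, $\KK$ becomes
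\[
\KK(\xi)G=\frac1{2\pi}K_0(|\xi||\cdot|)*(\dv_yG^\perp+i\xi G^z),
\]
with $K_0$ the modified Bessel function. As $\xi\to0$, the kernels $\nabla_yK_0(|\xi||y|)$ and $\xi K_0(|\xi||y|)$ converge in $L^1_{loc}$ at the rate $|\xi|\log(1/|\xi|)$. By elliptic regularity for the transmission problem at $r=1$, it follows that $\KK:H^{s-1}_\pm\to H^s_\pm$ is bounded for $s\ge1$, and that on a cross-section
\begin{equation}\label{K0}
\|\KK(\xi)-\KK(0)\|_{H^{11}_\pm\to H^{12}_\pm}\le C|\xi|^{1/2}(1+|\xi|)^{12}.
\end{equation}

\begin{lemma}\label{lem:U}
Assume that $\|Y\|_{C^8}+\|q\|_{C^7}$ is small and $\|Y\|_{H^8}+\|q\|_{H^7}\le C$. Then $V$ is bounded in $H^7_\pm$. The map $\tilde Y\mapsto U[\Phi+\tilde Y,q]-u_R$ is analytic and bounded on a fixed ball of $H^4(\CC)$, with values in $H^4(\CC)$. Its derivative at $0$ is given by
\begin{equation}\label{DU}
DU[D\Phi\,\Xi]=\Xi\cdot\nabla U+D\Phi\,\mathcal V\Xi,\qquad \mathcal V\Xi=g^{-1}(f-d\varphi)|_\CC,
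\end{equation}
where $f=-1_\CC\,\iota_\Xi\omega_*$ and $\dv(\mathbf a(f-d\varphi))=0$ in $\R^3$.
\end{lemma}

\begin{proof}
The source $\bG$ is affine in $\nabla V$, and the coefficient $\mathbf a-I$ is a small multiplier. Hence $V=\KK\bG$ is solved by a Neumann series, which gives the bounds and the analyticity. A displacement $\xi$ of the fluid changes the vorticity by $\curl(\xi\times\omega)$ and the velocity by $\mathbb P(\xi\times\omega)$. Formula \eqref{DU} is the pull-back of this statement.
\end{proof}

We let the labels move with the axisymmetric field
\[
b=(1+\varpi)\pp_\theta+w\,\pp_z,\qquad \varpi=\varpi(t,r,z),\quad w=w(t,r,z).
\]
The condition $\pp_t\omega_*+\LL_b\,\omega_*=0$, with $\LL_b$ the Lie derivative, reads
\begin{equation}\label{qeq}
q_t+\pp_z(2\varpi+qw)=0 .
\end{equation}
Suppose that \eqref{qeq} holds and that the error
\begin{equation}\label{E}
E=\Phi_t+b\cdot\nabla\Phi-U[\Phi,q]
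\end{equation}
vanishes in $\CC$. Then $\omega$ is transported by $u$ as a two-form, so $u$ solves \eqref{euler}. In terms of $Y$ and $V$,
\begin{equation}\label{E2}
E=Y_t+(1+\varpi)\pp_\theta Y+w\,\pp_zY+\varpi Jy+we_3-V .
\end{equation}

At $Y=0$ and $q=0$, formula \eqref{DU} becomes $DU[Y]=JY+\mathcal AY$, where
\[
\mathcal AY=-2\,\mathbb P(1_\CC JY)|_\CC .
\]
The linearized equation is therefore $Y_t+\LL_\theta Y=\mathcal AY$. On fields of mode $j$ proportional to $e^{i\xi z}$, the operator $\mathcal A$ acts as an operator $\mathcal A_{j,\xi}$ on $L^2(D)$, and
\begin{equation}\label{Abound}
\|\mathcal A_{j,\xi}\|\le2,\qquad \dv\mathcal AY=0,\qquad \curl\mathcal AY=2(\pp_zY-e_3\dv Y).
\end{equation}
Kelvin's waves are its eigenfunctions.

\begin{lemma}\label{lem:kelvin}
For $m\geq1$ and $k\ne0$, the nonzero spectrum of $\mathcal A_{m,k}$ consists of isolated, algebraically simple eigenvalues $i\mu$ with $\mu$ real. The radial component of an eigenfunction does not vanish on $\pp D$.
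\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of divergence-free $L^2$ fields on $\R^2$, of mode $m$ and wavenumber $k$, that are gradients outside $D$. The operator $A_0=-2\mathbb P1_DJ$ is skew-adjoint on $\mathcal H$. It has the same nonzero spectrum as $\mathcal A_{m,k}$, with the same multiplicities, because the two operators are products of the same two factors in opposite order. It is compact. Indeed, \eqref{Abound} bounds $A_0w$ in $H^1(D)$, since the mode is fixed, and the exterior part of $A_0w$ lies in a space of dimension one.

Let $\mathcal A_{m,k}e=i\mu e$ with $\mu\neq0$, and suppose $e^r=0$ on $\pp D$. The field $w=-2\mathbb P(1_DJe)$ equals $i\mu e$ in $D$. Its normal component vanishes on $\pp D$, so $w=0$ outside $D$. The jump of its tangential components is proportional to $e^r$, so it vanishes too. By \eqref{Abound}, $w$ is then a solution of $\curl w=(2k/\mu)w$ on all of $\R^2$ with compact support, and hence $w=0$. This proves the last claim. It also shows that the eigenspace has dimension one, and skew-adjointness gives algebraic simplicity.
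\end{proof}

The eigenvalues and eigenfunctions are analytic in $k$. We normalize the eigenfunction $e(k)$ of our branch by $e^r=e^{im\theta}$ on $\pp D$.

\section{The equations in a twisting frame}\label{sec:twist}

From now on all fields are invariant under the rotation by $2\pi/m$. We put $\LL=\LL_\theta/m$ and call mode $jm$ the $j$-th \emph{harmonic}. The indices $o$ and $e$ denote the sums of the odd and of the even harmonics.

We extend $k(\zeta)$ from a neighbourhood of $\operatorname{supp}A$ to a Gevrey function $\R\to I$ that is constant for large $|\zeta|$. In what follows $k=k(z/t)$ and $\nu=\nu(k)$. The non-mean parts of all fields will be supported in
\[
\Sigma=\{(t,z):z/t\in\operatorname{supp}A\},
\]
where $\phi$ is defined. We write each field as $e^{\phi\LL}$ applied to a new field, for which we keep the same letter. This amounts to the substitution
\[
\pp_t\to D_t=\pp_t+\nu\LL,\qquad \pp_z\to D_z=\pp_z+k\LL .
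\]

We take the mean displacement to be radial, $\bar Y=a(t,r,z)\,y$. We treat $V$ as an independent unknown and introduce the mean density $1+\rho$. The unknowns are
\[
\bv=(Y',V',\bar V,a,\varpi,w),\qquad \bp=(\rho,q).
\]
We impose the equations
\begin{equation}\label{sys}
\begin{aligned}
D_tY'+(1+\varpi)\pp_\theta Y'+wD_zY'-V'&=0&&\text{in }D,\\
\Delta_*^{-1}\big[(\Delta_y+D_z^2)V'+\dv_y\bG'^\perp+D_z\bG'^z\big]&=0&&\text{in }\R^2,\\
\bar V-\KK(-i\pp_z)\bar\bG&=0&&\text{in }\{r<2\},\\
(a+\varpi+a\varpi)Jy+we_3-\bar V^{tan}&=0&&\text{in }D,\\
\overline{\det D\Phi}-1-\rho&=0&&\text{in }D,
\end{aligned}
\end{equation}
together with
\begin{equation}\label{mean}
\rho_t+\pp_z\big((1+\rho)w\big)=0,\qquad q_t+\pp_z(2\varpi+qw)=0 .
\end{equation}
Here $\Delta_*=\Delta_y+k_*^2\LL^2$ for a fixed $k_*\in I$, and $\bar V^{tan}$ is $\bar V$ without its radial component. These equations express \eqref{G}, \eqref{qeq} and $E=0$, with one exception. The mean radial component of $E=0$ has been replaced by the conservation law for $\rho$. We recover it in the proof of Proposition~\ref{prop:app}.

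We use the following Hilbert spaces on the cross-section.
\begin{itemize}
\item $Y'$, $\LL Y'$, $ay$, $\varpi y$ and $w$ belong to $H^{12}(D)$, while $\rho$ and $q$ belong to $H^{11}(D)$.
\item $\bar V\in H^{12}_\pm$ is continuous across $\pp D$.
\item $V'$ is continuous across $\pp D$, and $e^{c_0r}\nabla^i\LL^jV'\in L^2(\R^2\setminus\pp D)$ for $i+j\le12$. Here $0<c_0<\min_I|k|$ is fixed.
\end{itemize}
The five lines of \eqref{sys} take values in $H^{12}(D)$, the space of $V'$, the space of $\bar V$, $H^{12}(D)$ and $H^{11}(D)$. Two points need comment.

First, $|k\LL|>c_0$ on non-mean fields, so $-\Delta_y-k^2\LL^2$ is coercive with the weight $e^{c_0r}$. By elliptic regularity it is an isomorphism from the space of $V'$ onto the space of sums $\dv_yG_1+G_2$, where $G_1$ and $G_2$ have $11$ and $10$ derivatives in the same piecewise, weighted sense.

Second, a radial function $f$ satisfies $f=\int_0^1(\dv(fy))(sy)\,s\,ds$. Hence $fy\in H^{12}$ implies $f\in H^{11}$ and $r\nabla^{12}f\in L^2$. Multiplication by $f$ is then bounded on the functions of $H^{12}(D)$ that vanish at the origin, such as $\pp_\theta Y'$ and $aJy$.

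Let $\mathcal F(\bv,\bp;k)$ be the left side of \eqref{sys} with $D_t$, $D_z$ and $\KK(-i\pp_z)$ replaced by $\nu\LL$, $k\LL$ and $\KK(0)$. We call it the \emph{frozen} map. It is analytic for small $(\bv,\bp)$ and $k$ near $I$, and it commutes with rotations. We write \eqref{sys} as
\begin{equation}\label{FS}
\mathcal F(\bv,\bp;k)=\mathcal S[\bv,\bp].
\end{equation}
Apart from the term $(\KK(-i\pp_z)-\KK(0))\bar\bG$, the operator $\mathcal S$ is an analytic function of $\bv$, $\bp$, their derivatives in $(t,z)$ of order at most two, and $k$, $k_z$. It vanishes at $(\bv,\bp)=0$. Each of these local terms contains a derivative in $(t,z)$ or a factor $k_z$.

\begin{lemma}\label{lem:frozen}
For $k\in I$, the operator $P=\pp_\bv\mathcal F(0,0;k)$ is invertible on the sum of all harmonics other than $\pm1$. On the first harmonic it is Fredholm of index zero. Its kernel there is spanned by a vector $\ee(k)$ whose $Y'$-component is $e(k)$. Let $\mathsf E\bv=(Y',0,0,0,0)$. There is a functional $\ell=\ell(k)$ on the first harmonic with $\ell P=0$ and $\ell\mathsf E\ee=1$.
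\end{lemma}

\begin{proof}
The mean block is triangular. Keeping the terms linear in $\bp$, its homogeneous equations give
\begin{equation}\label{meanlin}
\dv_y(ay)=\rho,\qquad \bar V=-aJy+W[q]e_3\ \text{ in }D,\qquad \varpi=-2a,\qquad w=W[q].
\end{equation}
The inhomogeneous equations are solved in the same order.

In the non-mean block we eliminate $V'$. This leaves
\[
(\mu\LL-\mathcal A)Y'=F,\qquad F\in H^{12}(D),
\]
where $\mathcal A=\mathcal A_{jm,jk}$ on the $j$-th harmonic. For $|j|\ge2$ we have $|j\mu|-2\ge c|j|$. By \eqref{Abound} the equation is uniquely solvable on these harmonics, with $\|\LL^{i+1}Y'\|_{L^2}\le C\|\LL^iF\|_{L^2}$. For $j=\pm1$, Lemma~\ref{lem:kelvin} gives the Fredholm alternative in $L^2$, and the spectral projection gives $\ell$.

It remains to prove regularity. Put $X=\mathcal AY'$, so that $\mu\LL Y'=X+F$. With $\pp_z$ replaced by $k\LL$ in $\dv$ and $\curl$, \eqref{Abound} gives
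\[
\dv X=0,\qquad \curl X=\frac{2k}\mu(X+F)-\frac2\mu\,e_3\,\LL^{-1}\dv F .
\]
The planar div-curl estimate then yields, for $1\le s\le12$,
\[
\|X\|_{H^s}\le C\big(\|\LL X\|_{H^{s-1}}+\|F\|_{H^s}\big).
\]
The same holds for $\LL^iX$ and $\LL^iF$. Since $\LL^iX\in L^2$ for $i\le12$, induction on $s$ gives $X\in H^{12}$. Hence $\LL Y'\in H^{12}$.
\end{proof}

We now solve the frozen equation up to its one obstruction. Let $\bs$ be an element of the target space of $\mathcal F$. By the implicit function theorem there are unique analytic functions
\[
\bv=\bv(\alpha,\bp,\bs;k),\qquad \mathcal B=\mathcal B(\alpha,\bp,\bs;k)\in\mathbb C,
\]
defined for small $\alpha\in\mathbb C$, $\bp$ and $\bs$, such that
\begin{equation}\label{LS}
\mathcal F(\bv,\bp;k)-\bs=2\re(\mathcal B\,\mathsf E\ee),\qquad \ell\mathsf E\bv=\alpha .
\end{equation}
Analyticity is meant in the real and imaginary parts of $\alpha$. Both functions commute with rotations, which multiply $\alpha$ and $\mathcal B$ by a phase. In particular, if $\alpha=0$ and $\bs'=0$, then $\bv'=0$ and $\mathcal B=0$.

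\begin{lemma}\label{lem:real}
We have
\[
\mathcal B=-\ell\bs+i\alpha\,\mathcal G(|\alpha|^2,\bp;k)+\mathcal B_1 ,
\]
where $\mathcal G$ is real and $\mathcal G(0,0;k)=0$. The term $\mathcal B_1$ is at least quadratic in $(\alpha,\bp,\bs)$ and vanishes for $\bs=0$.
\end{lemma}

\begin{proof}
The linear part follows from $\ell P=0$. For $\bs=0$, equivariance under rotations gives $\mathcal B=i\alpha\mathcal G(|\alpha|^2,\bp)$ with $\mathcal G$ complex.

Let $R=\operatorname{diag}(1,-1,-1)$. The Euler equations and $u_R$ are invariant under $u(t,x)\mapsto-Ru(-t,Rx)$. Correspondingly, the frozen problem is equivariant under
\[
Y\mapsto RY(R\,\cdot),\qquad V\mapsto-RV(R\,\cdot),
\]
with $a,\varpi,w,\rho,q$ unchanged. The first line of $\mathcal F$ transforms like $V$. By our normalization, the map on $Y$ sends $e$ to $\bar e$, so it sends $\alpha$ to $\bar\alpha$. Uniqueness in \eqref{LS} gives $\mathcal B(\bar\alpha,\bp,0)=-\overline{\mathcal B(\alpha,\bp,0)}$. Hence $\mathcal G$ is real.
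\end{proof}

Next we identify the linear part of $\ell\mathcal S$. Let $\Lambda=t\pp_t+z\pp_z$. On the first harmonic, $P=i\nu\mathsf E+P_0(k)$, where $P_0$ is a polynomial of degree two in $k$. The linear part of \eqref{sys} is obtained by replacing $i\nu$ with $i\nu+\pp_t$ and $k$ with $k-i\pp_z$. So the linear part of $-\mathcal S$ is $\mathcal S_1-\frac12P_0''\pp_z^2$, where
\[
\mathcal S_1=\mathsf E\,\pp_t-iP_0'\,\pp_z-\tfrac i2k_zP_0'' .
\]
In this formula and the next lemma, primes denote derivatives in $k$.

\begin{lemma}\label{lem:transport}
Near $\Sigma$ we have $\ell\,\mathcal S_1(\alpha\ee)=t^{-1}(\Lambda+\frac12)\alpha$ for every function $\alpha(t,z)$.
\end{lemma}

\begin{proof}
Differentiating $P\ee=0$ once and twice in $k$, and applying $\ell$, we get
\[
\ell P_0'\ee=-i\nu',\qquad \ell\big[P_0''\ee+2(i\nu'\mathsf E+P_0')\ee'\big]=-i\nu'' .
\]
Since $k_t=\nu'k_z$, it follows that
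\[
\ell\,\mathcal S_1(\alpha\ee)=\alpha_t-\nu'\alpha_z-\tfrac12\nu''k_z\alpha .
\]
Finally $-\nu'(k)=z/t$, and therefore $-\nu''k_z=1/t$.
\end{proof}

\section{The first approximation and the modulation system}\label{sec:mod}

We take $(\alpha,\bp,\bs)$ as unknown functions of $(t,z)$ and define $\bv$ by \eqref{LS}. Then \eqref{FS} is equivalent to $\bs=\mathcal S$ and $\mathcal B=0$. Let
\[
g_1(k)|\alpha|^2+g_2(k)\bp
\]
be the part of $\mathcal G$ that is linear in $(|\alpha|^2,\bp)$. It is real. Replacing $\ell\bs$ by $\ell\mathcal S$ in the equation $\mathcal B=0$, we obtain the amplitude equation
\begin{equation}\label{amp}
t^{-1}(\Lambda+\tfrac12)\alpha+i\alpha(g_1|\alpha|^2+g_2\bp)+\mathcal N=0,
\end{equation}
where
\begin{equation}\label{N}
\mathcal N=\mathcal B_1+i\alpha(\mathcal G-g_1|\alpha|^2-g_2\bp)-\big[\ell\mathcal S+\ell\mathcal S_1(\alpha\ee)\big].
\end{equation}

By \eqref{meanlin}, the mean equations \eqref{mean} have the form
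\begin{equation}\label{mean2}
\bp_t+\pp_z\big(\bM\bp+|\alpha|^2\bR_2(k)+\bR_3\big)=0,\qquad \bM(\rho,q)=(W[q],-4a[\rho]).
\end{equation}
Here $a[\rho]$ solves $\dv_y(ay)=\rho$, and $\bR_3$ is analytic in $(\alpha,\bp,\bs)$. Every term of $\bR_3$ is even, and either contains $\bs$ or is at least quadratic in $(|\alpha|^2,\bp)$.

For a source $\bR$ that decays as $t\to\infty$, we set
\begin{equation}\label{duh}
\mathcal M[\bR](t)=\int_t^\infty e^{(t'-t)\bM\pp_z}\,\pp_z\bR(t')\,dt' .
\end{equation}
This solves $\bp_t+\pp_z(\bM\bp+\bR)=0$. The first approximation of the mean flow is
\[
\bp^0=\mathcal M\big[t^{-1}A^2\bR_2\big].
\]
By scaling, $\bp^0=t^{-1}F(z/t)$ for some profile $F$. Convergence of the integral and Gevrey bounds for $\bp^0$ are proved in Lemma~\ref{lem:mean}. We define
\begin{equation}\label{Theta}
\Theta=-\big(g_1A^2+g_2F\big),
\end{equation}
and look for a solution of the form
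\[
\alpha=t^{-1/2}e^{i\Theta\log t}(A+\beta),\qquad \beta=\beta_1+i\beta_2,\qquad \bp=\bp^0+\tilde\bp,
\]
with $\beta_1,\beta_2$ real. Put $\eta=2A\beta_1+|\beta|^2$, and let $\Lambda^{-1}$ denote integration from $t=\infty$ along the rays $z/t=\text{const}$. Then it suffices to solve
\begin{equation}\label{fix}
\begin{aligned}
\bs&=\mathcal S[\bv,\bp],\\
\beta&=\Lambda^{-1}\Big[-i(A+\beta)(g_1\eta+t\,g_2\tilde\bp)-t^{3/2}e^{-i\Theta\log t}\mathcal N\Big],\\
\tilde\bp&=\mathcal M\big[t^{-1}\eta\,\bR_2+\bR_3\big].
\end{aligned}
\end{equation}
We write this system as $\bx=\mathcal T\bx$, with $\bx=(\bs,\beta_1,\tilde\bp,\beta_2)$. The only operations in $\mathcal T$ that are nonlocal in $z$ act along rays or on mean fields. So $\mathcal T$ preserves the class of functions for which $\beta$ and $\bs'$ are supported in $\Sigma$, and we work in that class. The map $\mathcal T$ loses derivatives. We will not find a fixed point, but we will iterate it many times.

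\section{The linear modulation problems}\label{sec:norms}

Let $f(t,z)$ take values in a Hilbert space, and put
\[
|f|_t=t^{-1/2}\|f(t)\|_{L^2(\R)}+t^{1/2}\|\pp_zf(t)\|_{L^2(\R)} .
\]
This norm controls $\sup_z\|f\|$ and is submultiplicative up to a constant. It is invariant under dilation along rays.

Fix $\epsilon=10^{-3}$. For large $T$ set
\[
N=\lfloor T^{0.55}\rfloor,\qquad \lambda=N^{2(1-\sigma)},\qquad \lambda_t=\lambda\big(2-(T/t)^\epsilon\big).
\]
For $n\le N$ and $p\in\R$, with $\pp=(\pp_t,\pp_z)$, define
\begin{equation}\label{norm}
\|f\|_{n,p}=\sum_{|\gamma|\le n}\ \sup_{t\ge T}\ t^p\,\frac{(\lambda_tt)^{|\gamma|}}{\gamma!}\,|\pp^\gamma f|_t .
\end{equation}
For coefficients that do not decay in $z$ we use the same notation, with $|f|_t$ replaced by $\sup_z(\|f\|+t\|\pp_zf\|)$.

The letter $d$ will denote an absolute integer that bounds the number of derivatives lost in one application of $\mathcal T$. We fix $\sigma>1$ so close to $1$ that $\lambda^{-d}\le T^\epsilon$. In particular $N/\lambda\le T^{0.6}$. All constants below are independent of $T$ and $n$.

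\begin{lemma}\label{lem:calc}
For $T$ large the following hold.
\begin{enumerate}
\item $\|f_1f_2\|_{n,p_1+p_2}\le C\|f_1\|_{n,p_1}\|f_2\|_{n,p_2}$.
\item If $|\pp^\gamma f|_t\le C^{|\gamma|+1}|\gamma|!^\sigma t^{-p-|\gamma|}$ for all $\gamma$, then $\|f\|_{N,p}\le C'$.
\item A function of $k(z/t)$ that is holomorphic near $I$ has coefficient norm $\|\cdot\|_{N,0}$ at most $C$ times its supremum. Also $\|e^{\pm i\Theta\log t}\|_{N,-\epsilon}\le C$.
\item $\|\pp f\|_{n-1,p+0.4}\le C\|f\|_{n,p}$.
\item $\|(\KK(-i\pp_z)-\KK(0))f\|_{n-13,p+0.2}\le C\|f\|_{n,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is the Leibniz rule. For (2), use $|\gamma|!\le2^{|\gamma|}\gamma!$ and $|\gamma|!^{\sigma-1}\le N^{(\sigma-1)|\gamma|}$, and note that $\lambda N^{\sigma-1}\to0$.

For (3), consider Taylor polynomials of degree $N+1$ at a point, with the $\ell^1$ norm of radius $4\lambda t$. By the same computation, the non-constant parts of $k(z/t)$ and of $\Theta\log t$ have norms $o(1)$ and $o(1)\log t$. Here we use the Gevrey bounds for $\bp^0$ from Lemma~\ref{lem:mean}, whose proof does not depend on (3). We substitute these polynomials into the power series of the outer function, and recall that $\Theta$ is real. Since $\lambda_t\le2\lambda$, the sum in \eqref{norm} then converges geometrically.

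In (4), one derivative costs at most $CN/(\lambda t)\le Ct^{-0.4}$. Statement (5) follows from (4), \eqref{K0} and the inequality
\[
|\xi|^{1/2}(1+|\xi|)^{12}\le C\big(t^{-0.2}+t^{0.2}|\xi|+|\xi|^{13}\big). \qedhere
\]
\end{proof}

By (1) and (3), an analytic map with coefficients depending on $k$ acts on functions that are small in $\|\cdot\|_{n,0}$, and it can be estimated term by term in its power series.

The next lemma shows that integration along rays recovers one derivative at almost no cost. This is the reason for letting $\lambda_t$ increase.

\begin{lemma}\label{lem:ray}
If $p>0$, then $\|\Lambda^{-1}f\|_{n,p}\le C\|f\|_{n,p}$. If $p=p_1+p_2+1>\epsilon$, then
\[
\|\Lambda^{-1}(c\,\pp f)\|_{n-1,p-\epsilon}\le C\lambda^{-1}\|c\|_{n,p_1}\|f\|_{n,p_2}.
\]
\end{lemma}

\begin{proof}
Let $j=|\gamma|$. Since $\pp^\gamma\Lambda=(\Lambda+j)\pp^\gamma$,
\[
t^j|\pp^\gamma\Lambda^{-1}f|_t\le\int_t^\infty t'^j|\pp^\gamma f|_{t'}\frac{dt'}{t'} .
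\]
The first bound follows because $\lambda_t$ increases. We also have $t'^{-1-\epsilon}dt'=d\lambda_{t'}/(\epsilon\lambda T^\epsilon)$, and so
\[
t^{p-\epsilon}\int_t^\infty t'^{-p}\Big(\frac{\lambda_t}{\lambda_{t'}}\Big)^j\frac{dt'}{t'}\le\frac C{j+1}.
\]
Thus $\|\Lambda^{-1}f\|_{n,p-\epsilon}$ is bounded by the sum \eqref{norm} for $f$ with an extra factor $C/(|\gamma|+1)$ in each term. For $\pp f$, this weaker sum with exponent $p_2+1$ is at most $C\lambda^{-1}\|f\|_{n,p_2}$. By the Leibniz rule, multiplication by $c$ is bounded for the weaker sum as well.
\end{proof}

\begin{lemma}\label{lem:mean}
There is an absolute integer $d_0$ such that, for $p\ge1$,
\[
\|\mathcal M[\bR]\|_{n-d_0,p}\le C\lambda^{-d_0}\|\bR\|_{n,p}.
\]
Moreover $|\pp^\gamma\bp^0|_t\le C^{|\gamma|+1}|\gamma|!^\sigma t^{-1-|\gamma|}$ for all $\gamma$.
\end{lemma}

\begin{proof}
Let $\Delta_D$ be the Dirichlet Laplacian of $D$. Since $a[\rho]y=\nabla\Delta_D^{-1}\rho$, the first component of $\bM^2(\rho,q)$ is $B\rho$, where $B=4(-\Delta_D)^{-1}$. Hence the first component of $e^{is\bM}\bp$ solves $\rho_{ss}=-B\rho$. As $B$ is positive, $\rho$ grows at most linearly in $L^2$. As $B$ gains two derivatives, repeated integration of the equation gives polynomial growth in $H^{11}$. One more integration bounds $q$. So $\|e^{is\bM}\|\le C(1+|s|)^{d_0-1}$ for some $d_0$.

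Derivatives commute with \eqref{duh}. By Plancherel's theorem,
\begin{equation}\label{pl}
\|\pp^\gamma\mathcal M[\bR](t)\|_{L^2}\le C\sum_{l<d_0}\int_t^\infty(t'-t)^l\,\|\pp_z^{l+1}\pp^\gamma\bR(t')\|_{L^2}\,dt' .
\end{equation}
With $j=|\gamma|$ and $\kappa=p-\frac12>0$ we have
\[
\int_t^\infty(t'-t)^l\,t'^{-j-l-1-\kappa}dt'=\frac{l!\,\Gamma(j+\kappa)}{\Gamma(j+l+1+\kappa)}\,t^{-j-\kappa}\le\frac{C\,t^{-j-\kappa}}{(j+1)^{l+1}} .
\]
The $l+1$ extra derivatives in \eqref{pl} cost a factor $C((j+1)/\lambda)^{l+1}$ in the weights of \eqref{norm}, and $\lambda_{t'}\ge\lambda_t$. The powers of $j+1$ cancel. The same computation applies to the $\pp_z$ part of $|\cdot|_t$, and the first claim follows. The second follows by inserting into \eqref{pl} the Gevrey bounds of $t^{-1}A^2\bR_2(k)$.
\end{proof}

\section{Construction of an accurate approximate solution}\label{sec:app}

We measure $\bx=(\bs,\beta_1,\tilde\bp,\beta_2)$ by
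\[
\|\bx\|_n=\|\bs_o\|_{n,0.6}+\|\bs_e\|_{n,1.1}+\|\beta_1\|_{n,0.09}+\|\tilde\bp\|_{n,1.08}+\|\beta_2\|_{n,0.07}.
\]
The small differences between the exponents reflect the order in which the unknowns drive each other: $\bs\to\beta_1\to\tilde\bp\to\beta_2$.

\begin{lemma}\label{lem:contr}
Let $T$ be large, $d\le n\le N$, and $\|\bx\|_n,\|\hat\bx\|_n\le1$. Then
\[
\|\mathcal T\bx\|_{n-d}\le\tfrac12,\qquad \|\mathcal T\bx-\mathcal T\hat\bx\|_{n-d}\le\tfrac12\|\bx-\hat\bx\|_n .
\]
\end{lemma}

\begin{proof}
The map $\mathcal T$ is given by convergent power series. We complexify its real unknowns and bound it on the ball $\|\bx\|_n\le2$. Write $f\prec t^{-p}$ if $\|f\|_{n-d,p-5\epsilon}\le C$ on this ball. The allowance $5\epsilon$ covers the factors $e^{\pm i\Theta\log t}$ and the losses in Lemmas~\ref{lem:ray} and~\ref{lem:mean}. Terms of high degree contain more phase factors, but each of these comes with a factor $t^{-1/2}$.

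All our maps commute with the rotation by $\pi/m$, which changes the sign of $\alpha$ and of the odd harmonics. Thus odd quantities are odd in $(\alpha,\bs_o)$ and even quantities are even in $(\alpha,\bs_o)$. It follows that
\[
\alpha,\ \bv_o\prec t^{-1/2},\qquad \bp,\ \bv_e\prec t^{-1},\qquad \bv_1-\alpha\ee\prec t^{-0.6},
\]
where $\bv_1$ is the first harmonic of $\bv$.

\smallskip
\emph{The equation for $\bs$.} Each local term of $\mathcal S$ contains a derivative or a factor $k_z$, and so gains $t^{-0.4}$. The nonlocal term is even and gains $t^{-0.2}$. Hence
\[
\mathcal S_o\prec t^{-0.9},\qquad \mathcal S_e\prec t^{-1.2}.
\]

\emph{The equation for $\tilde\bp$.} We have $\eta\prec t^{-0.09}$, because $|\beta|^2\prec t^{-0.14}$. The largest terms of $\bR_3$ are those linear in $\bs_e$ and the products of $\alpha$ with $\bs_o$, so $\bR_3\prec t^{-1.1}$. By Lemma~\ref{lem:mean} the new $\tilde\bp$ is $\prec t^{-1.09}$.

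\smallskip
\emph{The equation for $\beta$.} We examine the terms of \eqref{N}. The quantity $\mathcal B_1$ is odd, is at least quadratic and contains $\bs$, so $\mathcal B_1\prec t^{-1.6}$. The second term is $\prec t^{-5/2}$. The nonlinear part of $\ell\mathcal S$ is $\prec t^{-1.9}$. What remains is
\[
\ell\,\mathcal S_1(\bv_1-\alpha\ee)-\tfrac12\ell P_0''\,\pp_z(\pp_z\bv_1).
\]
It consists of a term with a factor $k_z$, which is $\prec t^{-1.6}$, and of terms $c\,\pp f$ with $c$ a function of $k$ and $f\prec t^{-0.6}$. Lemma~\ref{lem:ray} gives
\[
\Lambda^{-1}\big[t^{3/2}e^{-i\Theta\log t}\mathcal N\big]\prec t^{-0.1}.
\]
The factor $g_1\eta+t\,g_2\tilde\bp$ is $\prec t^{-0.08}$. It is real by Lemma~\ref{lem:real}. Therefore it enters the equation for $\beta_1$ only through its product with $\beta_2$, which is $\prec t^{-0.15}$. So the new $\beta_1$ is $\prec t^{-0.1}$ and the new $\beta_2$ is $\prec t^{-0.08}$.

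\smallskip
Each component has gained at least $t^{-0.01+5\epsilon}$ over its weight. Hence $\|\mathcal T\bx\|_{n-d}\le CT^{-0.005}$ on the ball of radius $2$. Cauchy's inequality gives the Lipschitz bound on the unit ball.
\end{proof}

We call a quantity \emph{negligible} if it is $O(e^{-ct^{0.55}})$ for some $c>0$. We now undo the twist and return to the fields of Section~\ref{sec:tube}.

\begin{prop}\label{prop:app}
For $t\ge T_1$, with $T_1$ large, there are $Y,q,\varpi,w$ that satisfy \eqref{qeq} exactly, and for which $\|E\|_{H^5(\CC)}$ is negligible. They obey
\begin{equation}\label{bounds}
\begin{gathered}
\|Y\|_{C^8}+\|Y_t\|_{C^7}+\|V\|_{L^\infty(r<2)}\le Ct^{-1/2},\qquad \|(q,\varpi,w)\|_{C^7}\le Ct^{-1},\\
\|Y\|_{H^8}+\|q\|_{H^7}\le C .
\end{gathered}
\end{equation}
On $\pp\CC$,
\begin{equation}\label{Yr}
Y^r=2t^{-1/2}A\cos(m\theta+\phi+\Theta\log t)+O(t^{-0.57}).
\end{equation}
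\end{prop}

\begin{proof}
\emph{Step 1: iteration.} Let $\bx^j=\mathcal T^j(0)$. These functions do not depend on $T$. By Lemma~\ref{lem:contr}, on $t\ge T$ and for $(j+1)d\le N$ we have
\[
\|\bx^{j}\|_{N-jd}\le1,\qquad \|\bx^{j+1}-\bx^j\|_{N-(j+1)d}\le2^{-j}.
\]
Let $j_l=\lfloor N/(2d)\rfloor$ be computed with $T=2^l$. Take a dyadic partition of unity $\chi_l(t)$, with $\chi_l$ supported in $[2^{l+1},2^{l+3}]$, and set
\[
\bx=\sum_l\chi_l\,\bx^{j_l}.
\]
On the support of $\chi_l$, both $\bx-\bx^{j_l}$ and $\bx^{j_l+1}-\bx^{j_l}$ are $O(t^C2^{-j_{l-1}})$, together with any fixed number of derivatives. They are therefore negligible.

The errors of $\bx^j$ in $\bs=\mathcal S$, \eqref{amp} and \eqref{mean2} are obtained by applying to $\bx^{j+1}-\bx^j$ differential operators of order at most one. These equations are local in time. So the fields $\bv,\bp$ built from $\bx$ satisfy \eqref{sys} and \eqref{mean} up to errors that are negligible in $L^2_z$, with values in the spaces of Section~\ref{sec:twist}. The same holds for any fixed number of derivatives in $(t,z)$.

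Pointwise, $|\alpha|\le Ct^{-1/2}$ and $\|\bp\|\le Ct^{-1}$. Derivatives in $(t,z)$ of the twisted fields decay faster. This gives \eqref{bounds} for $Y,q,\varpi,w$, and also \eqref{Yr}.

\smallskip
\emph{Step 2: the equation for $q$.} Given $\varpi$ and $w$, equation \eqref{qeq} is a linear transport equation for $q$. Its coefficient $w$ is $O(t^{-1})$ together with its derivatives. We remove its error by solving from $t=\infty$. The correction is negligible in $H^{11}(\CC)$.

\smallskip
\emph{Step 3: the velocity.} Let $\hat V$ be the field provided by $\bv$, and let $V$ be the true solution of \eqref{G}. In $\{r<2\}$, the field $\hat V-\KK\bG(\hat V)$ is the sum of a term that is negligible in $H^1$ and a term $\Delta^{-1}(\dv_yG_1+G_2)$. Here $e^{c_0r}G_1$ and $e^{c_0r}G_2$ are negligible in $L^2$, and they are supported in $|z|\le Ct$.

In the kernel formula for $\Delta^{-1}$, the only factor that is unbounded in $\xi$ is $\log|\xi|$ near $\xi=0$. It is square integrable there, and the $L^1_z$ norm of $G_2$ is negligible too. So the whole expression is negligible in $H^1(r<2)$. Since $\bG$ is affine in $\nabla V$ with a small coefficient, $\hat V-V$ is negligible in $H^1(r<2)$. Both fields are polynomially bounded in $H^7_\pm$, so $\hat V-V$ is also negligible in $L^\infty$. This completes \eqref{bounds}.

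\smallskip
\emph{Step 4: the mean radial equation.} Comparing \eqref{E2} with \eqref{sys}, we find $E=\varkappa\,y+E_1$, where $\varkappa=\varkappa(t,r,z)$ and $E_1$ is negligible in $H^1(\CC)$. Let $\mathsf j=\det D\Phi$. Since $\dv u=0$,
\[
\mathsf j_t+\dv(\mathsf j\,b)=\dv(\mathsf j\,D\Phi^{-1}E).
\]
The mean of the left side is $\bar{\mathsf j}_t+\pp_z(\bar{\mathsf j}w)$. It is negligible in $L^2$, by the last line of \eqref{sys} and by \eqref{mean}. Hence $\dv(\varkappa\mathbf c)$ is negligible in $L^2$, where
\[
\mathbf c=\overline{\mathsf j\,D\Phi^{-1}y}=y+O(t^{-1/2})\quad\text{in }C^1 .
\]
For large $t$ we have $\dv\mathbf c\ge1$ in $\CC$ and $\mathbf c\cdot y>0$ on $\pp\CC$. Therefore
\[
\int_\CC\varkappa\dv(\varkappa\mathbf c)=\frac12\int_\CC\varkappa^2\dv\mathbf c+\frac12\int_{\pp\CC}\varkappa^2\,\mathbf c\cdot y\ \ge\ \frac12\int_\CC\varkappa^2 .
\]
So $E$ is negligible in $L^2(\CC)$. It is polynomially bounded in $H^7(\CC)$ by Lemma~\ref{lem:U}, and interpolation gives the bound in $H^5$.
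\end{proof}

\section{The linearized Euler equations}\label{sec:lin}

Let $\Phi,q,b$ be as in Proposition~\ref{prop:app}, and let $\mathcal V$ be the operator in \eqref{DU}. It is bounded on $L^2(\CC)$ and, by Lemma~\ref{lem:U}, on $H^4(\CC)$. We consider
\begin{equation}\label{lin}
\Xi_t+[b,\Xi]=\mathcal V\Xi+F\qquad\text{in }\CC .
\end{equation}
No boundary condition is needed, because $b$ is tangent to $\pp\CC$.

\begin{prop}\label{prop:lin}
There is $C_1$ such that, whenever the integral below is finite, problem \eqref{lin} has a solution $\Xi$, linear in $F$, with
\[
\|\Xi(t)\|_{H^4}\le C_1\int_t^\infty e^{C_1\sqrt{t'}}\|F(t')\|_{H^4}\,dt' .
\]
\end{prop}

\begin{proof}
Equation \eqref{lin} is a transport equation with a bounded perturbation. We solve it with zero data at a finite final time, prove a bound independent of that time, and let the time tend to infinity.

\smallskip
\emph{Step 1: energy.} Let $f=-1_\CC\iota_\Xi\omega_*$ and $v=f-d\varphi$, as in \eqref{DU}. Set
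\[
\mathcal E(\Xi)^2=\int_{\R^3}\mathbf a\,v\cdot v=\min_\psi\int_{\R^3}\mathbf a(f-d\psi)\cdot(f-d\psi).
\]
Then $\|\mathcal V\Xi\|_{L^2}\le C\mathcal E(\Xi)$ and $\mathcal E(\Xi)\le C\|\Xi\|_{L^2}$. Extend $\varpi$ and $w$ so that they vanish for $r\ge2$. By \eqref{qeq},
\[
(\pp_t+\LL_b)f=-1_\CC\,\iota_{\mathcal V\Xi+F}\,\omega_* .
\]
We change variables by the flow of $b$ and use the minimizing property of $\varphi$. This gives
\[
\frac d{dt}\mathcal E^2=\int_{\R^3}\big((\pp_t+\LL_b)\mathbf a\big)v\cdot v-2\int_\CC(\det D\Phi)\,\omega_*(\mathcal V\Xi+F,\mathcal V\Xi),
\]
where $\mathbf a$ is differentiated as a tensor density. The term $\omega_*(\mathcal V\Xi,\mathcal V\Xi)$ vanishes. The Euclidean metric is invariant under $\pp_\theta$, so \eqref{bounds} gives $(\pp_t+\LL_b)\mathbf a=O(t^{-1/2})$. Hence
\[
\Big|\frac{d\mathcal E}{dt}\Big|\le Ct^{-1/2}\mathcal E+C\|F\|_{L^2}.
\]
Directly from \eqref{lin},
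\[
\Big|\frac d{dt}\|\Xi\|_{L^2}\Big|\le C\mathcal E+Ct^{-1}\|\Xi\|_{L^2}+\|F\|_{L^2}.
\]
Therefore $\mathcal E_*(\Xi)=\mathcal E(\Xi)+t^{-1/2}\|\Xi\|_{L^2}$ satisfies
\begin{equation}\label{en}
\Big|\frac{d\mathcal E_*}{dt}\Big|\le Ct^{-1/2}\mathcal E_*+C\|F\|_{L^2}.
\end{equation}

\emph{Step 2: tangential derivatives.} Let $Z=(\LL_\theta,\pp_z)$. The field $Z^\gamma\Xi$ solves \eqref{lin} with the source
\[
Z^\gamma F+[Z^\gamma,\mathcal V]\Xi-[Z^\gamma,\LL_b]\Xi .
\]
The fields $Z$ preserve $\CC$. Differentiating the equation for $\varphi$, we bound the first commutator in $L^2$ by $C\sum_{|\gamma'|<|\gamma|}\|Z^{\gamma'}\Xi\|_{L^2}$. The fields $\pp_z^jb$ with $j\geq1$ are tangential and of size $O(t^{-1})$. So the second commutator is bounded by $Ct^{-1}\sum_{|\gamma'|\le|\gamma|}\|Z^{\gamma'}\Xi\|_{L^2}$.

Put $\mathcal E_j=\sum_{|\gamma|=j}\mathcal E_*(Z^\gamma\Xi)$. By \eqref{en}, for $j\le4$,
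\[
\Big|\frac{d\mathcal E_j}{dt}\Big|\le Ct^{-1/2}\mathcal E_j+Ct^{1/2}\sum_{i<j}\mathcal E_i+C\|F\|_{H^4}.
\]
Gronwall's lemma and induction on $j$ give the bound of the proposition for $\|Z^\gamma\Xi\|_{L^2}$ and $\|Z^\gamma\mathcal V\Xi\|_{L^2}$, $|\gamma|\le4$. Powers of $t$ are absorbed by increasing $C_1$.

\smallskip
\emph{Step 3: all derivatives.} Let $X=\mathcal V\Xi$. In $\CC$ we have
\[
\dv\big((\det D\Phi)X\big)=0,\qquad \curl(gX)=[\Omega_*,\Xi]-\Omega_*\dv\Xi .
\]
The field $\Omega_*$ is a combination of $\pp_z$ and $\pp_\theta$. Moreover
\begin{equation}\label{div}
(\pp_t+b\cdot\nabla)\dv\Xi=\Xi\cdot\nabla\dv b-X\cdot\nabla\log\det D\Phi+\dv F .
\end{equation}
Define
\[
\|\Xi\|_{(j)}=\sum_{|\gamma|\le4-j}\|Z^\gamma\Xi\|_{H^j},\qquad 0\le j\le4 .
\]
In the interior, the derivatives of $X$ are controlled by its divergence and curl. Near $\pp\CC$, its normal derivative is an algebraic combination of its divergence, its curl and its tangential derivatives. Hence, for $1\le j\le4$,
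\[
\|X\|_{(j)}\le C\Big(\|X\|_{(j-1)}+\|\Xi\|_{(j-1)}+\sum_{|\gamma|\le4-j}\|Z^\gamma\dv\Xi\|_{H^{j-1}}\Big).
\]
Transport by $b$ increases these norms at a rate at most $C/t$, because $b-\pp_\theta$ is tangential and $O(t^{-1})$ in $C^7$. Suppose that the bound of the proposition holds for $\|X\|_{(j-1)}$ and $\|\Xi\|_{(j-1)}$. By \eqref{div} it holds for the last sum above. It then holds for $\|X\|_{(j)}$, and by \eqref{lin} for $\|\Xi\|_{(j)}$. The case $j=0$ is Step~2, and the case $j=4$ is the claim.
\end{proof}

\section{Proof of Theorem \ref{teo1}}

We keep $q$ and $b$ from Proposition~\ref{prop:app} and look for an exact solution
\[
\Phi^*=\Phi+D\Phi\,\Xi .
\]
Differentiating \eqref{E} in space and using \eqref{DU}, we find that the equation
\[
\Phi^*_t+b\cdot\nabla\Phi^*=U[\Phi^*,q]
\]
is equivalent to \eqref{lin} with the source
\[
F(\Xi)=D\Phi^{-1}\Big(U[\Phi^*,q]-U[\Phi,q]-DU[D\Phi\,\Xi]-E-\Xi\cdot\nabla E\Big).
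\]
Fix $c>0$ such that $\|E\|_{H^5}\le Ce^{-2ct^{0.55}}$. Consider the set of continuous functions $\Xi:[T_0,\infty)\to H^4(\CC)$ with
\[
\sup_{t\ge T_0}e^{ct^{0.55}}\|\Xi(t)\|_{H^4}\le1 .
\]
By Lemma~\ref{lem:U}, on this set
\[
\|F(\Xi)\|_{H^4}\le Ce^{-2ct^{0.55}},\qquad \|F(\Xi)-F(\hat\Xi)\|_{H^4}\le Ce^{-ct^{0.55}}\|\Xi-\hat\Xi\|_{H^4}.
\]
Since $0.55>1/2$,
\[
e^{ct^{0.55}}\int_t^\infty e^{C_1\sqrt{t'}-2ct'^{\,0.55}}dt'\longrightarrow0\qquad\text{as }t\to\infty .
\]
By Proposition~\ref{prop:lin}, the map that sends $\Xi$ to the solution of \eqref{lin} with source $F(\Xi)$ is a contraction of this set when $T_0$ is large. Its fixed point gives $\Phi^*$. Equation \eqref{qeq} holds exactly, so the velocity $u$ defined by $(\Phi^*,q)$ solves \eqref{euler} on $[T_0,\infty)$.

It remains to check the stated properties. We have $\Phi^*-\mathrm{id}\in H^4(\CC)\subset C^2(\overline\CC)$, with $C^2$ norm $O(t^{-1/2})$. So $\Omega(t)=\Phi^*(\CC)$ is bounded by a $C^2$ graph $r=1+h$, and $h\to0$ as $|z|\to\infty$. The vorticity is $C^1$ in $\overline{\Omega(t)}$ and equals $2e_3+O(t^{-1/2})$ there.

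The tangential displacement and the first derivatives of $Y$ are $O(t^{-1/2})$. Hence $h=Y^r+O(t^{-1})$, and \eqref{asym} follows from \eqref{Yr}.

In $\{r<2\}$ the field $u\circ\Phi^*-u_R$ is continuous and belongs to $H^4_\pm$, so $u$ is Lipschitz there. By \eqref{bounds}, $|u-u_R|\le Ct^{-1/2}$ in this region. Formula \eqref{vel} and the last bound in \eqref{bounds} give $\|u-u_R\|_{L^2}\le C$. For $r>3/2$ the components of $u-u_R$ are harmonic and square integrable. The maximum principle and interior estimates then extend the uniform and Lipschitz bounds to all of $\R^3$. This completes the proof. \qed

\end{document}
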